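\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,booktabs,hyperref}

\DeclareMathOperator*{\argmin}{\arg\!\min}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pa}{\mathrm{pa}}
\newcommand{\Ch}{\mathcal{C}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{algorithm}{Algorithm}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]

\title{Minimax Rates for Causal Functions:\\
The Effective Dimension of a Graph with Hidden Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the minimax rate, up to logarithms, for estimating a dose response surface or counterfactual density in integrated error from a sequentially randomized study, for every directed acyclic graph. Hidden variables may take values in general spaces. Mechanisms have bounded densities, and only the causal function itself is assumed to be smooth. With $s$ derivatives the rate is $n^{-s/\{2s+\kappa(s)\}}$, where $\kappa(s)$ solves a knapsack problem whose budget is $2s$ and whose prices are distances in the graph. The same formula gives the minimax rate for the observed density of any Bayesian network with hidden variables. Every identifiable causal function can be estimated at this rate from observational data, up to a second order term. As a consequence, the inequality constraints implied by hidden variables can remove a curse of dimensionality that the equality constraints leave intact.
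\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Motivation}

A causal function describes how outcomes $Y$ would behave if treatments $D$ were set to the value $d$. When $d$ consists of $m$ doses and the function has $s$ derivatives, generic nonparametric theory offers the rate $n^{-s/(2s+m)}$, which is of little use unless $m$ is small. Singh, Xu, and Gretton \cite{singh} construct kernel estimators whose rates are governed by an effective dimension instead, for both the back door and the front door graph. Their effective dimension is a hypothesis on the spectrum of a covariance operator. An analyst who has drawn a causal graph has already made strong structural assumptions, so we ask what effective dimension those assumptions imply.

Without hidden variables, the joint density is a product of mechanisms, and the mechanism with the most arguments sets the rate. With hidden variables, the observed density factorizes only over districts, which are the groups of variables connected by confounding. For discrete data, Evans \cite{evans} proves that a hidden variable model has the same dimension as the nested Markov model, which keeps its equality constraints and discards its inequalities. It is therefore natural to expect that the largest district sets the rate, and that one hidden common cause brings back the full curse of dimensionality.

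We show that this expectation is wrong, and we find the correct exponent for every graph. The reason is that hidden variables transmit information at a cost. When mechanisms are bounded, passing a label with $r$ values through a hidden variable shrinks a signal by the factor $r^{-1/2}$. At resolution $1/k$, a coordinate has $k$ values and an $s$-smooth function has details of size $k^{-s}$. Moving one coordinate across one hidden variable thus costs half a derivative. The effective dimension $\kappa(s)$ is the number of coordinates that can be gathered at a single vertex with a budget of $2s$ such moves.

For example, suppose each of $m$ doses affects its own binary response, and all of the responses share an arbitrary hidden cause. Then $\kappa(s)=\min(m,1+2s)$. The rate is never slower than $n^{-s/(4s+1)}$, up to logarithms, whatever the number of doses.

\subsection{Contribution}

Conceptually, we define $\kappa(s)$ and prove that it determines the metric entropy of the causal functions compatible with a graph (Theorem~\ref{theorem:entropy}). It is computed by breadth first search and sorting. The result covers any number of treatments, outcomes, covariates, and hidden variables, in any arrangement. It places no rank, spectral, or smoothness condition on the hidden mechanisms.

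Statistically, we prove upper and lower bounds with the same exponent for sequentially randomized studies (Theorem~\ref{theorem:minimax}). Density estimation in a Bayesian network with hidden variables is a special case. We extend the upper bound to every identifiable causal function in observational studies (Theorem~\ref{theorem:obs}), and give conditions under which it remains optimal (Corollary~\ref{cor:obs}). We also show that a hidden variable model and its nested Markov model can have different minimax exponents (Proposition~\ref{prop:bell}).

Technically, the difficulty is that hidden variables have infinitely many states and may form loops, so there are no parameters to count. We compress all of them simultaneously, so that the \emph{product} of their numbers of states is about $\epsilon^{-2}$ at accuracy $\epsilon$. Disjoint cuts in the graph then turn this single budget into the knapsack problem.

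The results have three limits. The upper and lower bounds differ by a power of $\log n$, which depends on the graph. The estimators search over finite nets and are not computationally efficient. The loss is integrated error; Proposition~\ref{prop:bell} shows that the gain can disappear in $\sup$ norm.

\section{Related work}\label{sec:related}

Rates for dose response curves under selection on observables are studied in \cite{kennedy,bonvini,singh}. Kim and Wang \cite{kim} obtain minimax rates in a kernel model that depend on the complexity of the curve rather than that of the regression. In these works, the complexity of the curve is an assumption. We derive it from the graph. For observational data, we combine the identification algorithm \cite{tian,shpitser} with one step bias correction, as \cite{jung,bhattacharya} do for scalar effects, and with the minimum distance method of Yatracos \cite{yatracos}.

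For fully observed graphical models, the largest clique or factor replaces the ambient dimension in density estimation \cite{vta,kwon}. For one hidden variable, \cite{ledent,chhor} assume finitely many latent classes with smooth components, and \cite{vandermeulen} allows infinitely many under decay conditions. The closest antecedents of our single confounder example are the rates for matrix and tensor completion under max norm constraints \cite{cai,ghadermarzy}, where the squared error also scales as $n^{-1/2}$. A single hidden variable gives a convex hull, to which Maurey's sampling argument \cite{pisier} applies. Several independent hidden variables give a nonconvex model. We are not aware of earlier minimax exponents for general graphs with hidden variables of unrestricted cardinality.

The causal functions we study are tensor networks with infinite bond dimensions. The complexity bounds of \cite{michel,khavari} count parameters, so they require finite bonds. Our compression step applies the mixed differences of multi-index Monte Carlo \cite{hajiali} to Maurey's argument. Bounding the rank of a tensor network by a cut is standard \cite{cui}. Covering numbers of algebraic sets are studied in \cite{zhang,basu}; we derive the version we need from Warren's theorem \cite{warren}. In the lower bound, we make observed covariates uninformative by scrambling them at a fine scale, an idea due to Robins and Ritov \cite{ritov}.

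\section{Causal functions}\label{sec:problem}

Let $G$ be a directed acyclic graph with finite vertex set $W$, of which $O\subset W$ is observed. Vertex $i$ takes values $w_i$ in a Polish space with a reference probability measure $\nu_i$. It is either \emph{finite}, with at least two states and $\nu_i$ uniform, or \emph{continuous}, with $\nu_i$ nonatomic. We write $\nu_S$ for the product measure over $S\subset W$. Integrals and the norms $\|\cdot\|_1\leq\|\cdot\|_2$ are with respect to these measures.

The \emph{mechanism} of $i$ is a measurable function $f_i(w_i\mid w_{\pa(i)})\geq0$ that integrates to one for every value of the parents $\pa(i)$. It involves the \emph{family} $F_i=\{i\}\cup\pa(i)$. The joint density is $\prod_{i\in W}f_i$, and its margin over $O$ is the observed density $q_0$.

Fix disjoint sets of treatments $D\subset O$ and outcomes $Y\subset O$. Let $J$ be the set of continuous vertices in $Y\cup D$, which we call \emph{arguments}. Each $j\in J$ takes values in $[0,1]^{p_j}$ with Lebesgue measure. Let $A$ consist of $Y$ and all vertices with a directed path to $Y$ that contains no vertex of $D$. To exclude the parametric case, we suppose that some family $F_i$ with $i\in A$ contains an argument.

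\begin{definition}[Causal function]\label{def:theta}
The density of $Y$ under the intervention $D=d$ is
$$
\theta_0(y,d)=\int\prod_{i\in A}f_i(w_i\mid w_{\pa(i)})\,\dd\nu_{A\setminus Y},\qquad w_Y=y,\quad w_D=d.
$$
\end{definition}

This definition includes several familiar targets.
\begin{enumerate}
\item Dose response: take $Y$ binary. The mean of an outcome in $[0,1]$ reduces to this case upon replacing the outcome by a Bernoulli draw with that mean.
\item Counterfactual distribution: take $Y$ continuous, or take several outcomes.
\item Heterogeneous response: include the modifier $V$ in $Y$, and condition on it afterwards.
\item Observed density: take $D=\emptyset$ and $Y=O$, so that $\theta_0=q_0$.
\end{enumerate}
An $\mathbb{L}^1$ bound on $\theta_0$ controls, simultaneously, the probability of every event under every randomized choice of $d$ with bounded density.

Fix $s>0$ and $B>1$. We place two assumptions.

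\begin{assumption}[Bounded mechanisms]\label{assumption:bounded}
For each $i\in A$, $f_i\leq B$.
\end{assumption}

The bound is automatic for a finite vertex with at most $B$ states. It is also no restriction for a continuous hidden root. Any distribution on a Polish space is an image of $\nu_i$, so we may set $f_i=1$ and absorb the map into the children. Hence the assumption is vacuous when the vertices of $A$ are finite variables and hidden roots. For other continuous vertices, it is an overlap condition. Some such condition is needed, since deterministic children of one hidden variable can have any joint distribution.

\begin{assumption}[Smoothness]\label{assumption:smooth}
The function $\theta_0$ is $s$-smooth. Formally, let $b=\lceil s\rceil$. For each value of the finite variables in $Y\cup D$, its partial derivatives of orders $0,\ldots,b-1$ are bounded by $B$, and those of order $b-1$ are H\"older continuous with exponent $s-b+1$ and constant $B$.
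\end{assumption}

Let $\Theta$ be the set of causal functions generated by mechanisms satisfying both assumptions. Throughout, $c$ and $C$ are positive constants that may change from line to line. They depend on the graph, the state spaces, the smoothness, and $B$, but not on the mechanisms, the resolution, or the sample size.

\section{Algorithm}\label{sec:algorithm}

\subsection{Effective dimension}

Let $\Ch$ be the set of continuous vertices in $A\setminus Y$, which we call \emph{channels}. They are the continuous variables, hidden or observed, that Definition~\ref{def:theta} integrates out. A \emph{chain} of length $\ell\geq0$ is a sequence of distinct vertices $i_0,\ldots,i_\ell$ in $A$ such that consecutive families share a channel. For $i\in A$ and $j\in J$, let $\ell_{ij}$ be the length of the shortest chain from $i$ to a vertex whose family contains $j$. Thus $\ell_{ij}=0$ if $j\in F_i$, and $\ell_{ij}=\infty$ if no such chain exists.

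\begin{definition}[Effective dimension]\label{def:kappa}
With the convention $\infty\cdot0=0$, we define
$$
\kappa(s)=\max_{i\in A}\,\max\Bigg\{\sum_{j\in J}x_j:\quad 0\leq x_j\leq p_j,\quad \sum_{j\in J}\ell_{ij}x_j\leq2s\Bigg\}.
$$
\end{definition}

The inner problem is solved by filling the nearest arguments first. The value $\kappa(0)\geq1$ is the largest number of argument coordinates in one family. Every further coordinate has price at least one, so
\begin{equation}\label{eq:sandwich}
\kappa(0)\leq\kappa(s)\leq\kappa(0)+2s.
\end{equation}
When the channels are exactly the hidden vertices of $A$ and these are roots, chains between observed vertices follow the bidirected edges within $A$. Then $\kappa(s)$ increases piecewise linearly from the dimension of the largest family to that of the largest district together with its parents. We abbreviate $\kappa=\kappa(s)$.

\subsection{Metric entropy}

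Let $\mathcal{N}_1(\epsilon)$ and $\mathcal{N}_2(\epsilon)$ be the smallest sizes of $\epsilon$-nets of $\Theta$, consisting of elements of $\Theta$, in $\mathbb{L}^1$ and $\mathbb{L}^2$.

\begin{theorem}[Entropy of causal functions]\label{theorem:entropy}
For every graph, every $s>0$, and all sufficiently small $\epsilon$,
$$
c\,\epsilon^{-\kappa/s}\leq\log\mathcal{N}_1(\epsilon)\leq\log\mathcal{N}_2(\epsilon)\leq\epsilon^{-\kappa/s}\{\log(1/\epsilon)\}^{C}.
$$
\end{theorem}

\begin{proof}[Sketch]
Restrict the arguments to a grid with $k\approx\epsilon^{-1/s}$ points per axis. Sampling approximates $\theta_0$ by a short sum of models in which channel $e$ has $2^{t_e}$ states and $\prod_e2^{t_e}$ is at most about $k^{2s}$. The channels at distance $h$ from vertex $i$ form a cut, and these cuts are disjoint. If mechanism $i$ can move $\theta_0$ in $k^x$ independent directions, every cut must carry the directions that nearer arguments do not account for. Summing over $h$ gives the knapsack constraint. Conversely, Hadamard matrices placed along shortest chains realize every feasible allocation.
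\end{proof}

The complete proofs of the two bounds are in Supplements~\ref{sec:upper} and~\ref{sec:lower}.

\subsection{Estimators}

We observe $n$ independent draws from $q_0$ and denote the sample mean by $E_n$. We consider two designs.

\begin{assumption}[Sequential randomization]\label{assumption:random}
Each treatment has only observed parents. Its mechanism is fixed, known, and takes values in $[1/B,B]$.
\end{assumption}

Hidden variables may still confound the covariates, mediators, and outcomes. The assumption is vacuous when $D=\emptyset$.

\begin{assumption}[Identification]\label{assumption:id}
The observed density satisfies $1/B\leq q_0\leq B$. Moreover $\theta_0=\Phi(q_0)$, where $\Phi(q)$ is a function of $(y,d)$ built from $q$ and positive constants by a fixed finite sequence of products, quotients, and integrations over observed variables.
\end{assumption}

The identification algorithm returns a formula of this kind whenever the effect is identifiable in the graph \cite{tian,shpitser}; we integrate out any superfluous free variables. The back door and front door formulas are examples. For a function $\hat q$ with values in $[1/B,B]$, let $\dot\Phi$ be the derivative of $\Phi$ at $\hat q$ and let $\dot\Phi^*$ be its adjoint. Lemma~\ref{lemma:expansion} shows that both are well defined.

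\begin{algorithm}[Estimation over a net]\label{algorithm:net}
Set $\epsilon_n=n^{-s/(2s+\kappa)}$, and let $\Theta_n\subset\Theta$ be a smallest $\epsilon_n$-net in $\mathbb{L}^2$.
\begin{enumerate}
\item Under Assumption~\ref{assumption:random}, let $\omega=\prod_{j\in D}f_j^{-1}$ and set
$$
\hat\theta^{R}=\argmin_{\theta\in\Theta_n}\big\{\|\theta\|_2^2-2E_n(\omega\theta)\big\}.
$$
\item Under Assumption~\ref{assumption:id}, let $\hat q$ be a pilot estimate of $q_0$ from an independent sample, clipped to $[1/B,B]$. Let $\varphi$ range over the functions $\operatorname{sign}(\theta-\theta')$ with $\theta,\theta'\in\Theta_n$, and set
$$
\hat\mu(\varphi)=\int\varphi\,\Phi(\hat q)+E_n(\dot\Phi^*\varphi)-\int\hat q\,\dot\Phi^*\varphi,\qquad
\hat\theta^{ID}=\argmin_{\theta\in\Theta_n}\max_\varphi\Big|\int\varphi\,\theta-\hat\mu(\varphi)\Big|.
$$
\end{enumerate}
\end{algorithm}

\section{Comparison to nested Markov models}\label{sec:detail}

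Table~\ref{table:examples} evaluates Definition~\ref{def:kappa} for several graphs. The first two rows recover familiar exponents. In the third and fourth rows, scalar doses $D_1,\ldots,D_m$ affect binary responses through arrows $D_j\to Y_j$. The value of $\kappa(s)$ is the same if we add arrows among the responses, or if the responses are mediators and the target is the dose response of one final outcome that depends on them all. In the last three rows, all of the responses or emissions lie in one district, yet $\kappa(s)$ stops growing with $m$.

\begin{table}[ht]
\centering
\begin{tabular}{ll}
\toprule
Graph and target & $\kappa(s)$\\
\midrule
Back door or front door dose response, $D\in[0,1]^p$ & $p$\\
Joint density of a fully observed network & largest family dimension\\
$m$ doses, one hidden cause of all responses & $\min(m,1+2s)$\\
$m$ doses, a hidden cause for each pair $(Y_j,Y_{j+1})$ & $\min(m,2L+1)$\\
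Hidden Markov model, continuous states, $m$ scalar emissions & $\min(m,2L)$\\
\bottomrule
\end{tabular}
\caption{Effective dimensions. The last two rows are evaluated at $s=L(L+1)/2$ for an integer $L\geq1$.}
\label{table:examples}
\end{table}

The third row is the graph of a Bell experiment. Its equality constraints state that, for each $S$, the law of $(Y_j)_{j\in S}$ depends only on $(d_j)_{j\in S}$. These constraints define its nested Markov model \cite{richardson}. The hidden variable model also satisfies Bell inequalities.

\begin{proposition}[Inequality constraints change the exponent]\label{prop:bell}
Consider the graph with arrows $D_j\to Y_j$ and $U\to Y_j$ $(j=1,\ldots,m)$. Suppose the doses are independent and uniform on $[0,1]$, $Y_j\in\{-1,1\}$, $U$ is hidden and continuous, and $B\geq2$.
\begin{enumerate}
\item Over $\Theta$, the minimax $\mathbb{L}^1$ risk is $n^{-s/\{2s+\min(m,1+2s)\}}$ up to a power of $\log n$.
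\item Over all $s$-smooth causal functions satisfying the equality constraints, the minimax $\mathbb{L}^1$ risk is at least $cn^{-s/(2s+m)}$.
\item Over $\Theta$, the minimax $\sup$ norm risk is at least $cn^{-s/(2s+m)}$.
\end{enumerate}
\end{proposition}

The proof is in Supplement~\ref{sec:proof}. For ten doses and $s=1$, the first two rates are $n^{-1/5}$ and $n^{-1/12}$. The only additional assumption behind the faster rate is that the graph is correct. There is no conflict with the equality of dimensions in \cite{evans}. Dimension describes the limit $\epsilon\to0$ with a fixed number of states, whereas nonparametric estimation ties the accuracy $\epsilon=k^{-s}$ to the number of states.

\section{Minimax rates}\label{sec:rates}

\subsection{Randomized studies}

Our main statistical result is the following.

\begin{theorem}[Minimax rate for causal functions]\label{theorem:minimax}
Fix any graph, any $s>0$, and any design satisfying Assumption~\ref{assumption:random}. For all sufficiently large $n$,
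$$
c\,n^{-s/(2s+\kappa)}\leq\inf_{\hat\theta}\sup E\|\hat\theta-\theta_0\|_1
\leq\sup\big(E\|\hat\theta^{R}-\theta_0\|_2^2\big)^{1/2}\leq n^{-s/(2s+\kappa)}(\log n)^C,
$$
where the suprema are over all mechanisms of $W\setminus D$ that satisfy Assumptions~\ref{assumption:bounded} and~\ref{assumption:smooth}.
\end{theorem}

Taking $(Y,D)=(O,\emptyset)$ gives the minimax exponent for the observed density of any Bayesian network with hidden variables and bounded mechanisms. We denote the corresponding effective dimension by $\kappa_O(s)$. By~\eqref{eq:sandwich}, the exponent in Theorem~\ref{theorem:minimax} is at least $s/\{4s+\kappa(0)\}$, however large the graph and its districts.

\subsection{Observational studies}

We now allow unknown treatment mechanisms and hidden parents of treatments.

\begin{theorem}[Rate for identifiable causal functions]\label{theorem:obs}
Suppose Assumptions~\ref{assumption:bounded},~\ref{assumption:smooth}, and~\ref{assumption:id} hold. For all sufficiently large $n$,
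$$
E\|\hat\theta^{ID}-\theta_0\|_1\leq n^{-s/(2s+\kappa)}(\log n)^C+C\,E\|\hat q-q_0\|_2^2.
$$
\end{theorem}

The pilot error enters through its square. It can be controlled by a kernel assumption, or by applying Theorem~\ref{theorem:minimax} to the observed density.

\begin{corollary}[Attaining the randomized rate]\label{cor:obs}
Under the conditions of Theorem~\ref{theorem:obs}, a pilot based on $n$ further observations gives $E\|\hat\theta^{ID}-\theta_0\|_1\leq n^{-s/(2s+\kappa)}(\log n)^C$ in either of the following cases.
\begin{enumerate}
\item The density $q_0$ lies in a fixed ball of a reproducing kernel Hilbert space (RKHS) with a bounded continuous kernel.
\item All mechanisms are bounded by $B$, the continuous observed variables take values in unit cubes with Lebesgue measure, and $q_0$ is $s'$-smooth with
$$
\frac{2s'}{2s'+\kappa_O(s')}\geq\frac{s}{2s+\kappa(s)}.
$$
This inequality holds whenever $s'\geq s\,\kappa_O(0)/\{2\kappa(s)\}$.
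\end{enumerate}
In the second case, suppose that $s'=s$ and that $\kappa(s)$ is unchanged when chains may use only hidden channels. Then the minimax $\mathbb{L}^1$ risk over this observational model is at least $cn^{-s/(2s+\kappa)}$.
\end{corollary}

The first case needs no spectral decay. The sufficient condition in the second case involves the size of the largest family rather than the number of covariates. We do not determine the minimax rate of observational models in which the pilot term dominates, or in which every optimal allocation relies on observed channels that are known to be smooth.

\appendix

\section{Entropy upper bound proof}\label{sec:upper}

In this supplement, we (i) compress the channels, (ii) bound the rank of each compressed model, and (iii) convert ranks into covering numbers.

Let $k\geq2$ be a multiple of $b=\lceil s\rceil$. Restrict each argument coordinate to the grid $\{(l-1/2)/k:l=1,\ldots,k\}$, so that argument $j$ has $k^{p_j}$ values $a_j$. An \emph{array} is a real function of $a=(a_j)_{j\in J}$. It has $K=k^{P}$ entries, where $P=\sum_jp_j$, and $\|\cdot\|_{\mathrm{grid}}$ denotes their root mean square. Let $\mathcal{T}$ be the set of arrays
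$$
T(a)=\int\prod_{i\in A}g_i(a,u)\,\dd\nu_{\Ch}(u),\qquad|g_i|\leq1,
$$
where each $g_i$ is measurable and depends only on the arguments and channels in $F_i$.

Let $\gamma=|\Ch|$. For a vector $t=(t_e)_{e\in\Ch}$ of nonnegative integers, write $|t|=\sum_et_e$ and define
$$
\Psi_t(g)(a)=\sum_u\prod_{i\in A}g_i(a,u),\qquad u_e\in\{1,\ldots,2^{t_e}\}.
$$
Here each $g_i$ is an arbitrary real table indexed by the arguments and channels in $F_i$. Thus $\Psi_t$ is a polynomial map of degree $|A|$ between Euclidean spaces. Let $\mathcal{V}_t$ be the intersection of its image with $[-1,1]^K$.

\subsection{Compression}

\begin{lemma}[Simultaneous compression of channels]\label{lemma:compress}
For every $T\in\mathcal{T}$ and every integer $L\geq0$, there exist $T_t\in\mathcal{V}_t$ such that
$$
\Big\|T-\sum_{|t|\leq L}T_t\Big\|_{\mathrm{grid}}\leq C(L+1)^\gamma2^{-L/2}.
$$
\end{lemma}

\begin{proof}
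For each channel $e$, draw $U_{e,1},U_{e,2},\ldots$ from $\nu_e$, all independently. Let $\nu_{e,h}$ be the empirical measure of the first $2^h$ draws. Set $\delta_{e,0}=\nu_{e,0}$ and $\delta_{e,h}=\nu_{e,h}-\nu_{e,h-1}$ for $h\geq1$. The latter puts mass $-2^{-h}$ on each of the first $2^{h-1}$ draws and mass $2^{-h}$ on each of the next $2^{h-1}$. Define
$$
T_t(a)=\int\prod_{i\in A}g_i(a,u)\prod_{e\in\Ch}\delta_{e,t_e}(\dd u_e).
$$
\begin{enumerate}
\item Membership. The measure $\delta_{e,t_e}$ is a weighted sum over $2^{t_e}$ draws, and its weights can be absorbed into $g_e$ because $e\in F_e$. Its total variation is at most one, so $|T_t|\leq1$. Hence $T_t\in\mathcal{V}_t$.

\item Second moment. Let $\gamma'$ be the number of channels with $t_e\geq1$. For each of them, pair draw $l$ with draw $l+2^{t_e-1}$ for $l\leq2^{t_e-1}$. Then $2^{|t|}T_t(a)$ is a sum of $2^{|t|-\gamma'}$ mixed differences, one for each way to choose a pair from every such channel. Each mixed difference is bounded by $2^{\gamma'}$.

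Two distinct mixed differences use different pairs in some channel. Exchanging the two draws in the first of these pairs preserves the joint law, reverses the sign of the first difference, and leaves the second unchanged. Their product therefore has mean zero, and
$$
E\{T_t(a)^2\}\leq2^{-2|t|}\,2^{|t|-\gamma'}\,4^{\gamma'}\leq2^{\gamma-|t|}.
$$

\item Summation. By telescoping, the sum of $T_t(a)$ over $t\in\{0,\ldots,M\}^{\Ch}$ is the integral of $\prod_ig_i$ against $\prod_e\nu_{e,M}$. This average has mean $T(a)$. Its variance is at most $\gamma2^{-M}$, since terms that share no draw are independent. Letting $M\to\infty$,
$$
E\Big\|T-\sum_{|t|\leq L}T_t\Big\|_{\mathrm{grid}}\leq\sum_{|t|>L}2^{(\gamma-|t|)/2}\leq C(L+1)^\gamma2^{-L/2}.
$$
\end{enumerate}
Some realization of the draws satisfies the same bound.
\end{proof}

\subsection{Rank}

\begin{lemma}[Rank and the knapsack]\label{lemma:rank}
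If $|t|\leq L$ and $L\geq2s\log_2k$, then the Jacobian of $\Psi_t$ has rank at most $|A|\,2^{L\kappa/(2s)}$ everywhere.
\end{lemma}

\begin{proof}
The map $\Psi_t$ is linear in each table. It suffices to fix $i\in A$ and all tables except $g_i$, and to show that $g_i\mapsto\Psi_t(g)$ has rank at most $2^{L\kappa/(2s)}$. Suppose this rank is positive, and write it as $k^x$ with $x\geq0$.
\begin{enumerate}
\item Disjoint cuts. For $h\geq1$, let $A_h$ be the set of vertices reached from $i$ by a chain of length less than $h$. The arguments in their families are $J_h=\{j:\ell_{ij}<h\}$. Let $P_h=\sum_{j\in J_h}p_j$. Let $\Ch_h$ be the set of channels that belong both to a family from $A_h$ and to a family from $A\setminus A_h$.

Vertices whose families share a channel have chain distances from $i$ that differ by at most one. So if $e\in\Ch_h$, the nearest vertex whose family contains $e$ is at distance exactly $h-1$. The sets $\Ch_h$ are therefore disjoint.

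\item One inequality for each cut. Summing over the channels on either side of $\Ch_h$ gives
$$
\Psi_t(g)(a)=\sum_{u_{\Ch_h}}I(a_{J_h},u_{\Ch_h})\,I'(a,u_{\Ch_h}),
$$
where $I$ is linear in $g_i$ and $I'$ does not involve $g_i$. The map thus factors through the space of tables $I$, so $k^x\leq k^{P_h}\prod_{e\in\Ch_h}2^{t_e}$. Take logarithms and sum over the disjoint cuts:
\begin{equation}\label{eq:cuts}
\sum_{h\geq1}(x-P_h)_+\leq\frac{L}{\log_2k}=2s\lambda,\qquad\lambda=\frac{L}{2s\log_2k}\geq1.
\end{equation}

\item The knapsack. Since the series~\eqref{eq:cuts} converges, $x$ is at most the total dimension of the arguments with $\ell_{ij}<\infty$. Distribute $x$ among these arguments, nearest first, subject to $x_j\leq p_j$. This allocation costs
$$
\sum_j\ell_{ij}x_j=\sum_{h\geq1}\,\sum_{j:\ell_{ij}\geq h}x_j=\sum_{h\geq1}(x-P_h)_+\leq2s\lambda.
$$
\end{enumerate}
Hence $(x_j/\lambda)$ is feasible in Definition~\ref{def:kappa}. We conclude that $x\leq\lambda\kappa$, that is, $k^x\leq2^{L\kappa/(2s)}$.
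\end{proof}

\subsection{Covering}

The map $\Psi_t$ may have far more parameters than its rank, so we need a covering bound that depends on the rank alone. We use Warren's theorem \cite{warren}: if $N\geq v$, then $N$ real polynomials of degree at most $m$ in $v$ variables take at most $(4\mathrm{e}mN/v)^v$ sign patterns in $\{-1,1\}^N$. In particular, the number of patterns is at most $(4\mathrm{e}mN)^v$ for all $N,m,v\geq1$.

\begin{lemma}[Covering a polynomial image]\label{lemma:cover}
Let $\Psi:\mathbb{R}^M\to\mathbb{R}^K$ be a polynomial map of degree at most $m$, where $m\geq1$, whose Jacobian has rank at most $R$ everywhere. For $0<\eta\leq1$, the set $\Psi(\mathbb{R}^M)\cap[-1,1]^K$ is covered by $(20\mathrm{e}mK/\eta)^{2R}$ closed cubes of side $\eta$.
\end{lemma}

\begin{proof}
Let $r\leq R$ be the maximal rank. If $r=0$ the image is a point, so suppose $r\geq1$. The minors of the Jacobian are polynomials, so $r$ is also the maximal rank over $\mathbb{C}^M$. Choose an affine map $\Lambda:\mathbb{C}^r\to\mathbb{C}^M$ such that $\Psi\circ\Lambda$ has rank $r$ at some point.

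The Zariski closures of $\Psi\{\Lambda(\mathbb{C}^r)\}$ and $\Psi(\mathbb{C}^M)$ are irreducible varieties of dimension $r$. One contains the other, so they coincide. By Chevalley's theorem, $\Psi\{\Lambda(\mathbb{C}^r)\}$ contains a nonempty Zariski open subset of this variety, and such a subset is dense in the Euclidean topology \cite[Sections I.8 and I.10]{mumford}. Consequently $\Psi(\mathbb{R}^M)$ lies in the Euclidean closure of the image of
$$
\tilde\Psi=\operatorname{Re}(\Psi\circ\Lambda),
$$
which is a polynomial map of degree at most $m$ in $2r$ real variables.

Choose at most $5/\eta$ thresholds with spacing $\eta$, the first below $-1$ and the last above $1$, such that none equals a constant coordinate of $\tilde\Psi$. They divide $\mathbb{R}^K$ into open boxes. Apply Warren's theorem to the at most $5K/\eta$ differences between a coordinate and a threshold. The image of $\tilde\Psi$ meets at most $(20\mathrm{e}mK/\eta)^{2r}$ boxes. The points at which none of these polynomials vanishes are dense in $\mathbb{R}^{2r}$, so the closures of those boxes cover the closure of the image. Every closed box that meets $[-1,1]^K$ is a cube of side $\eta$.
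\end{proof}

\subsection{Collecting results}

\begin{proof}[Proof of the upper bound in Theorem~\ref{theorem:entropy}]
We pass from arrays to functions.
\begin{enumerate}
\item Covering $\mathcal{T}$. Let $k$ be large. Take $L=\lceil2s\log_2k+C_1\log_2\log k\rceil$, with $C_1$ large enough that the error in Lemma~\ref{lemma:compress} is at most $k^{-s}$. There are at most $(L+1)^\gamma$ indices with $|t|\leq L$. For each of them, Lemma~\ref{lemma:rank} bounds the rank of $\Psi_t$ by $k^\kappa(\log k)^C$. Cover each $\mathcal{V}_t$ by Lemma~\ref{lemma:cover} with $\eta=k^{-s}(L+1)^{-\gamma}$, noting that $\log(K/\eta)\leq C\log k$. Sums of the centers form a $2k^{-s}$-net for $\mathcal{T}$ whose log cardinality is at most $k^\kappa(\log k)^C$.

\item Finite variables. Fix the values of the finite vertices in $Y\cup D$. On the grid, any $\theta\in\Theta$ equals $B^{|A|}$ times an average of elements of $\mathcal{T}$, one for each value of the finite vertices in $A\setminus Y$. There are boundedly many such values. Hence $\Theta$ can be partitioned into $\exp\{k^\kappa(\log k)^C\}$ classes such that, within each class, $\|\theta-\theta'\|_{\mathrm{grid}}\leq Ck^{-s}$ for every value of the finite vertices.

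\item Leaving the grid. Divide $[0,1]^P$ into cubes of side $b/k$, each containing $b^P$ grid points. On each cube, $\theta-\theta'$ is within $Ck^{-s}$ of a Taylor polynomial of degree less than $b$. Such a polynomial is determined by its values at those grid points. By equivalence of norms and rescaling, its root mean square over the cube is at most $C$ times its root mean square over the grid points. Summing over cubes, for each value of the finite vertices,
$$
\|\theta-\theta'\|_2\leq C\big(\|\theta-\theta'\|_{\mathrm{grid}}+k^{-s}\big).
$$
\end{enumerate}
Each class therefore has $\mathbb{L}^2$ diameter at most $Ck^{-s}$. Choose one element from each class, and take $k$ to be a sufficiently large multiple of $b\lceil\epsilon^{-1/s}\rceil$.
\end{proof}

\section{Lower bound proof}\label{sec:lower}

In this supplement, we construct one family of models that gives the lower bounds in Theorems~\ref{theorem:entropy} and~\ref{theorem:minimax}.

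\subsection{Construction}

Let the vertex $i_*$ and the allocation $(x_j)$ attain $\kappa$. Write $\ell_j=\ell_{i_*j}$. From now on, $j$ ranges over the arguments with $\ell_j<\infty$. Let $k$ be a power of two, and set
$$
r_j=2^{\lfloor x_j\log_2k\rfloor},\qquad N=\prod_jr_j\geq2^{-|J|}k^\kappa,\qquad\rho=\prod_jr_j^{-\ell_j/2}\geq k^{-s}.
$$
The last inequality is the budget constraint. Let $H_j$ be the Sylvester--Hadamard matrix of order $r_j$. It is symmetric with entries $\pm1$, and $r_j^{-1/2}H_j$ is orthogonal. Hence
$$
Q=\bigotimes_j\big(r_j^{-1/2}H_j\big)^{\ell_j}
$$
is an orthogonal matrix of order $N$.

\begin{lemma}[Packing]\label{lemma:packing}
There is a finite set $\mathcal{Z}\subset[-1,1]^N$ with $\log|\mathcal{Z}|\geq N$ such that $Q^\top v\in[-1,1]^N$ for all $v\in\mathcal{Z}$, and $N^{-1}\sum_a|v_a-v'_a|\geq1/(2\mathrm{e}^2)$ for distinct $v,v'\in\mathcal{Z}$.
\end{lemma}

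\begin{proof}
\v{S}id\'ak's inequality \cite{sidak} states that the standard Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. So $[-1,1]^N\cap Q[-1,1]^N$ has Gaussian measure at least $0.68^{2N}$, and volume at least $(2\pi)^{N/2}0.68^{2N}\geq1$. An $\ell^1$ ball of radius $N/(2\mathrm{e}^2)$ has volume $(N/\mathrm{e}^2)^N/N!\leq\mathrm{e}^{-N}$. A maximal separated subset therefore has at least $\mathrm{e}^N$ points.
\end{proof}

For $v\in\mathcal{Z}$, define the table $z=k^{-s}\rho^{-1}Q^\top v$, indexed by $\prod_j\{1,\ldots,r_j\}$. Then $|z|\leq1$ and $\rho Qz=k^{-s}v$. We build mechanisms that store $z$ at $i_*$.

\begin{enumerate}
\item Chains. For each $j$, fix a chain $i_*=i_{j,0},\ldots,i_{j,\ell_j}$ whose last family contains $j$. For $1\leq h\leq\ell_j$, fix a channel $e_{j,h}$ shared by the families of $i_{j,h-1}$ and $i_{j,h}$. Let $S$ be the set of vertices on these chains, and let $\Ch_*$ be the set of selected channels. Different chains may overlap.

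\item Labels on channels. For each $(j,h)$, define a label $u_{j,h}\in\{1,\ldots,r_j\}$ and a sign $\xi_{j,h}\in\{-1,1\}$ as functions of the value of $e_{j,h}$. For each $e\in\Ch_*$, define one more sign $\sigma_e(w_e)$. Since $\nu_e$ is nonatomic, we can make all of these labels and signs uniform and mutually independent under $\nu_{\Ch_*}$.

\item Labels on arguments. Divide $[0,1/8]^{p_j}$ into $k^{p_j}$ equal cubes, and assign each label in $\{1,\ldots,r_j\}$ to the same number of cubes. In each cube, place a rescaled copy of a fixed nonzero smooth bump with values in $[0,1]$ and support in the interior. Repeat the labels and bumps on the translate of $[0,1/8]^{p_j}$ by $(1/2,0,\ldots,0)$. Let $\psi_j(w_j)$ be the sum of the bumps. Let $a_j(w_j)$ be the label, equal to one outside these two regions. Set $u_{j,\ell_j+1}=a_j(w_j)$.

\item Factors. Make the following assignments:
\begin{itemize}
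\item the entry of $z$ with index $(u_{j,1})_j$ to $i_*$;
\item the entry $H_j(u_{j,h},u_{j,h+1})$ to $i_{j,h}$, for $1\leq h\leq\ell_j$;
\item the sign $\xi_{j,h}$ to both $i_{j,h-1}$ and $i_{j,h}$, for $1\leq h\leq\ell_j$;
\item the function $\psi_j$ to $i_{j,\ell_j}$.
\end{itemize}
Let $g_i$ be the product of everything assigned to $i$, so $g_i=1$ for $i\notin S$. Then $|g_i|\leq1$, and $g_i$ depends only on the variables in $F_i$.

\item Routes to the outcomes. For each $i\in A\setminus Y$, select a child $i^+\in A$. Let $\bar S$ be the smallest set that contains $S$ and contains $i^+$ for each of its elements $i\notin Y$. For $i\in A\setminus\Ch_*$, fix a function $\sigma_i(w_i)\in[-1,1]$ with mean zero and positive variance. If $\nu_i$ is Lebesgue measure on a unit cube, take $\sigma_i=\cos(2\pi w_{i1})$, where $w_{i1}$ is the first coordinate.

\item Mechanisms. For a small constant $\beta>0$, set
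$$
f_i=1+\beta\chi_i,\qquad\chi_i=\sigma_i\,g_i\prod_{i'\in\bar S\setminus Y:\,(i')^+=i}\sigma_{i'}\qquad(i\in\bar S).
$$
Set $f_i=1$ for all other vertices, including the treatments.
\end{enumerate}

\subsection{Properties}

\begin{lemma}[Hard family]\label{lemma:family}
For $\beta$ sufficiently small, independently of $k$, the functions $(f_i)$ are mechanisms with the following properties.
\begin{enumerate}
\item Their causal functions $\theta_v$ belong to $\Theta$, and $\|\theta_v-\theta_{v'}\|_1\geq ck^{-s}$ for distinct $v,v'\in\mathcal{Z}$.
\item The variables outside $\Ch_*$ have density $\Pi_0+\Pi_1\tau_v$, where
$$
\tau_v=k^{-s}\,v_{a(w)}\prod_j\psi_j(w_j),\qquad a(w)=\{a_j(w_j)\}_j.
$$
Here $\Pi_0-1$ and $\Pi_1$ are polynomials in $(\sigma_i)_{i\notin\Ch_*}$. Their coefficients are $O(\beta)$ and do not depend on $k$ or $v$.
\item Any two of these densities have Kullback--Leibler divergence at most $Ck^{-2s}$.
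\end{enumerate}
\end{lemma}

\begin{proof}
We first check that $\int\sigma_ig_i\,\dd\nu_i=0$ for every value of the parents. If $i\in\Ch_*$, then $\sigma_i$ is independent of the labels and signs that enter $g_i$. If $i$ is an argument, then shifting $w_{i1}$ by $1/2$ modulo one preserves $g_i$ and reverses $\sigma_i$. In all other cases, $g_i$ does not depend on $w_i$. So each $f_i$ is a mechanism with values in $[1-\beta,1+\beta]$.

Expand the joint density as
\begin{equation}\label{eq:expand}
\prod_{i\in\bar S}(1+\beta\chi_i)=\sum_{I\subset\bar S}\beta^{|I|}\prod_{i\in I}\chi_i,
\end{equation}
and integrate over $\Ch_*$. The sign $\xi_{j,h}$ appears only in the factors of $i_{j,h-1}$ and $i_{j,h}$. A term therefore vanishes unless $I$ contains both or neither. All chains start at $i_*$, so every surviving term has $I\cap S=\emptyset$ or $I\supset S$.

Terms of the first kind involve only the functions $\sigma_i$. Terms of the second kind are monomials in the $\sigma_i$ multiplied by $\prod_{i\in S}g_i$, in which the signs $\xi_{j,h}$ cancel. Averaging successively over $u_{j,1},\ldots,u_{j,\ell_j}$ applies $H_j/r_j$ to the $j$th index of $z$ a total of $\ell_j$ times. Hence
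$$
\int\prod_{i\in S}g_i\,\dd\nu_{\Ch_*}=\rho\,(Qz)_{a(w)}\prod_j\psi_j(w_j)=\tau_v.
$$
The signs $\sigma_e$ with $e\in\Ch_*$ are independent of the labels and integrate separately. This proves the second claim. The densities are at least $(1-\beta)^{|A|}$ and differ by at most $Ck^{-s}$. Bounding the Kullback--Leibler divergence by the chi-squared divergence proves the third claim.

To find $\theta_v$, integrate~\eqref{eq:expand} over all of $A\setminus Y$. For $i\in\bar S\setminus Y$, the function $\sigma_i$ appears only in $\chi_i$ and $\chi_{i^+}$, so a surviving $I$ contains both or neither. Each vertex of $\bar S$ is reached from $S$ by steps $i\mapsto i^+$. Only $I=\emptyset$ and $I=\bar S$ remain, and
$$
\theta_v=1+\beta'\tau_v\prod_{i\in\bar S\cap Y}\sigma_i,\qquad\beta'=\beta^{|\bar S|}\prod_{i\in\bar S\setminus Y}\int\sigma_i^2\,\dd\nu_i\in(0,\beta].
$$
The function $\tau_v$ is a sum of smooth bumps with disjoint supports, width $1/(8k)$, and height at most $k^{-s}$. Its H\"older norm of order $s$ is therefore bounded uniformly in $k$ and $v$. Since $B>1$, both assumptions hold for small $\beta$, and $\theta_v\in\Theta$.

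Finally, $|\cos(2\pi w_{j1})|\geq2^{-1/2}$ on the support of $\psi_j$. Each label vector accounts for the fraction $1/N$ of $\int\prod_j\psi_j$, and this integral does not depend on $k$. Thus $\|\theta_v-\theta_{v'}\|_1\geq ck^{-s}N^{-1}\sum_a|v_a-v'_a|$, and Lemma~\ref{lemma:packing} completes the first claim.
\end{proof}

\subsection{Collecting results}

\begin{proof}[Proof of the lower bound in Theorem~\ref{theorem:entropy}]
Take $k$ to be the largest power of two for which the separation in Lemma~\ref{lemma:family} exceeds $2\epsilon$. Then $\log\mathcal{N}_1(\epsilon)\geq N\geq c\,\epsilon^{-\kappa/s}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{theorem:minimax}]
Let $k$ be the smallest power of two above $C_2n^{1/(2s+\kappa)}$, and draw $v$ uniformly from $\mathcal{Z}$. By the separation in Lemma~\ref{lemma:family}, it suffices to show that every rule for recovering $v$ errs with probability bounded away from zero.
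\begin{enumerate}
\item Hidden channels. Suppose we observe all variables outside $\Ch_*$. By Fano's inequality, the error probability is at least
$$
1-\frac{Cnk^{-2s}+\log2}{N}.
$$
Since $N\geq2^{-|J|}k^\kappa$, this is at least $3/4$ when $C_2$ and $n$ are large.

\item Observed channels. Some channels in $\Ch_*$ may be observed, so we also randomize how they encode their labels. Call the tuple of labels and signs on $e\in\Ch_*$ its \emph{code}, and let $M_e$ be the number of possible codes. Divide the state space of $e$ into $M$ cells of equal mass, where $M$ is a multiple of every $M_e$. Assign codes to cells by a uniformly random map that uses each code equally often, independently across channels and independently of $v$. Every assignment yields a model as in Lemma~\ref{lemma:family}, with the same $\theta_v$.

The joint law of the codes and the variables outside $\Ch_*$ does not depend on the assignment. Condition on these quantities for all $n$ units. Given also the assignment, each unit's cell is uniform among the $M/M_e$ cells with its code, and its position within the cell follows $\nu_e$. So some two units share a cell of $e$ with probability at most $n^2M_e/M$. After averaging over the assignment, the law of the sequence of cells is invariant under permutations of the cells. Given that no cell repeats, it is therefore uniform on sequences of distinct cells.

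It follows that, up to total variation distance $n^2\sum_eM_e/M$, the sample of $\Ch_*$ is independent of $v$ and of the other variables. For large $M$, the error probability is at least $2/3$ even if every vertex is observed.

\item Other designs. So far the treatments are uniform. Accept each observation with probability $B^{-|D|}\prod_{j\in D}f_j$, where now $(f_j)_{j\in D}$ are the known mechanisms in Assumption~\ref{assumption:random}. Accepted observations are independent draws from the given design, and the acceptance rate is $B^{-|D|}$. Thus $\lceil2B^{|D|}n\rceil$ observations from the uniform design yield $n$ observations from the given design with probability tending to one. Apply the first two steps at this larger sample size, increasing $C_2$ if necessary. For large $n$, the error probability under the given design is at least $1/2$.
\end{enumerate}
The minimax risk is therefore at least $ck^{-s}\geq cn^{-s/(2s+\kappa)}$.
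\end{proof}

\section{Finite sample rate proof}\label{sec:proof}

Throughout this supplement, $\theta_*\in\Theta_n$ satisfies $\|\theta_*-\theta_0\|_2\leq\epsilon_n$. By Theorem~\ref{theorem:entropy} and the choice of $\epsilon_n$,
\begin{equation}\label{eq:net}
n^{-1}\log(2|\Theta_n|)\leq\epsilon_n^2(\log n)^C.
\end{equation}

\subsection{Randomized studies}

\begin{proof}[Proof of the upper bound in Theorem~\ref{theorem:minimax}]
Multiplying the joint density by $\omega$ removes the treatment mechanisms. The vertices outside $A\cup D$ have no children in $A$, so they integrate out in reverse topological order. Hence, for bounded $\varphi(y,d)$,
$$
E(\omega\varphi)=\int\varphi\,\theta_0,\qquad E(\omega^2\varphi^2)\leq B^{|D|}\int\varphi^2\theta_0\leq B^{|D|+1}\|\varphi\|_2^2.
$$
The definition of $\hat\theta^R$ then gives
$$
\|\hat\theta^R-\theta_0\|_2^2\leq\epsilon_n^2+2(E_n-E)\{\omega(\hat\theta^R-\theta_*)\}.
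$$
For $x>0$, let $\zeta^2=\{\log(2|\Theta_n|)+x\}/n$. By Bernstein's inequality and a union bound, with probability at least $1-\mathrm{e}^{-x}$, every $\theta\in\Theta_n$ satisfies
$$
|(E_n-E)\{\omega(\theta-\theta_*)\}|\leq C\big(\zeta\|\theta-\theta_*\|_2+\zeta^2\big).
$$
On this event, $\|\hat\theta^R-\theta_0\|_2^2\leq C(\epsilon_n^2+\zeta^2)$. Integrate over $x$ and apply~\eqref{eq:net}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bell}]
Seen from $Y_j$, the dose $D_j$ has price zero and all other doses have price one. Seen from $U$, all doses have price one. Hence $\kappa=\min(m,1+2s)$, and Theorem~\ref{theorem:minimax} gives the first claim.

For the second claim, consider $\theta_0=1+y_1\cdots y_mT(d)$ with $|T|\leq1$. Every proper subset of the responses is uniform and independent of the doses, so the equality constraints hold. The doses and the product $Y_1\cdots Y_m$ are sufficient. This is the problem of one binary outcome with $m$ doses as parents, for which $\kappa=m$. Apply the lower bound in Theorem~\ref{theorem:minimax} to that graph.

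For the third claim, let $U$ encode signs $(\xi_1,\ldots,\xi_m)$ that are uniform subject to $\prod_j\xi_j=1$. Let $\psi$ be a smooth bump supported in $(0,1)$ with values in $[0,1]$ and maximum one. Set $f_j=1+\beta k^{-s/m}\xi_jy_j\psi(kd_j)$. Then $\theta_0=1+\beta^mk^{-s}\prod_jy_j\psi(kd_j)$, which lies in $\Theta$ for small $\beta$. It differs from the constant function by $\beta^mk^{-s}$ in $\sup$ norm, while the Kullback--Leibler divergence is at most $Ck^{-2s-m}$. Le Cam's two point bound with $k=n^{1/(2s+m)}$ gives the claim.
\end{proof}

\subsection{Observational studies}

\begin{lemma}[Second order expansion]\label{lemma:expansion}
Suppose $\hat q$ and $q_0$ take values in $[1/B,B]$. The derivative $\dot\Phi$ of $\Phi$ at $\hat q$ is a linear operator with $\|\dot\Phi h\|_1\leq C\|h\|_1$, so $\|\dot\Phi^*\varphi\|_\infty\leq C\|\varphi\|_\infty$. Moreover,
$$
\|\Phi(q_0)-\Phi(\hat q)-\dot\Phi(q_0-\hat q)\|_1\leq C\|q_0-\hat q\|_2^2.
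$$
\end{lemma}

\begin{proof}
For $g\geq0$, define the function $\mathcal{M}g=\sum_{I\subset O}\int g\,\dd\nu_I$, where the term $I=\emptyset$ is $g$ itself. Then $\|\mathcal{M}g\|_1=2^{|O|}\|g\|_1$ and $\int\mathcal{M}g\,\dd\nu_I\leq C\mathcal{M}g$. By Jensen's inequality, $(\mathcal{M}g)^2\leq C\mathcal{M}(g^2)$.

Let $h$ be bounded, and evaluate the formula at $\hat q+th$, for $t$ such that this function lies in $[1/(2B),2B]$. We claim that every intermediate expression $\phi_t$ satisfies, pointwise,
$$
1/C\leq\phi_t\leq C,\qquad|\partial_t\phi_t|\leq C\mathcal{M}|h|,\qquad|\partial_t^2\phi_t|\leq C\mathcal{M}(h^2),
$$
and that $\partial_t\phi_t$ at $t=0$ is linear in $h$. The claim holds for $\hat q+th$ and for constants. It is preserved under products and quotients by the rules of differentiation and the bound on $(\mathcal{M}g)^2$. It is preserved under integration by dominated convergence and the bound on $\int\mathcal{M}g\,\dd\nu_I$. By induction, it holds for $\Phi$.

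Integrating the first derivative bound gives the operator bound, which extends to all of $\mathbb{L}^1$ by density. Taylor's theorem on $0\leq t\leq1$ with $h=q_0-\hat q$ gives the remainder bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:obs}]
Condition on $\hat q$. For each $\varphi$ in Algorithm~\ref{algorithm:net},
$$
\hat\mu(\varphi)-\int\varphi\,\theta_0=(E_n-E)(\dot\Phi^*\varphi)-\int\varphi\,\{\Phi(q_0)-\Phi(\hat q)-\dot\Phi(q_0-\hat q)\}.
$$
Let $Z$ be the largest absolute value of the left hand side over the at most $|\Theta_n|^2$ choices of $\varphi$. By Lemma~\ref{lemma:expansion}, Hoeffding's inequality, and~\eqref{eq:net},
$$
E(Z\mid\hat q)\leq\epsilon_n(\log n)^C+C\|\hat q-q_0\|_2^2.
$$
The criterion that defines $\hat\theta^{ID}$ is at most $\epsilon_n+Z$ at $\theta_*$, and hence also at $\hat\theta^{ID}$. Taking $\varphi=\operatorname{sign}(\hat\theta^{ID}-\theta_*)$ gives $\|\hat\theta^{ID}-\theta_*\|_1\leq2(\epsilon_n+Z)$. Therefore $\|\hat\theta^{ID}-\theta_0\|_1\leq3\epsilon_n+2Z$.
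\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:obs}]
Clipping to $[1/B,B]$ does not increase the pilot error, so we bound the error before clipping.
\begin{enumerate}
\item Kernel pilot. Let $\hat q$ minimize $\|q\|_2^2-2E_n(q)$ over the ball of the RKHS $\mathcal{H}$, and let $\phi$ be its feature map. Then
$$
\|\hat q-q_0\|_2^2\leq2(E_n-E)(\hat q-q_0)\leq C\|(E_n-E)\phi\|_{\mathcal{H}}.
$$
The kernel is bounded, so the right hand side has expectation at most $Cn^{-1/2}\leq C\epsilon_n$.

\item Graphical pilot. Theorem~\ref{theorem:minimax} with $(Y,D)=(O,\emptyset)$ gives
$$
E\|\hat q-q_0\|_2^2\leq n^{-2s'/\{2s'+\kappa_O(s')\}}(\log n)^C\leq\epsilon_n(\log n)^C.
$$
By~\eqref{eq:sandwich}, $2s'/\{2s'+\kappa_O(s')\}\geq2s'/\{4s'+\kappa_O(0)\}$. The latter is at least $s/(2s+\kappa)$ exactly when $2s'\kappa\geq s\,\kappa_O(0)$.

\item Optimality. Carry out the construction of Supplement~\ref{sec:lower} with chains that use only hidden channels, letting $\ell_j$ be their lengths. By hypothesis, the allocation still has total $\kappa$. The observed density is now a margin of $\Pi_0+\Pi_1\tau_v$, and $\sigma_i$ is a cosine for every continuous observed vertex in $A$. For small $\beta$, the observed density is therefore $s$-smooth and lies in $[1/B,B]$. So the hard family belongs to the observational model. The first step of the lower bound proof of Theorem~\ref{theorem:minimax} gives the result. \qedhere
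\end{enumerate}
\end{proof}

\end{document}
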